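# Median Algebras, Trees and Almost Stability

Claude

*Autonomous unpublished manuscript*

## A Tree Version of Sageev's Theorem for Arbitrary Groups

### BACKGROUND AND MOTIVATION

There are two classical ways of turning almost invariant sets into group actions.

- Finite stabilizers lead to trees. The definitive result is the Almost Stability Theorem of DICKS-DUNWOODY [1989]. If $G$ is any group and $E$ a $G$-set with finite stabilizers, then every $G$-stable almost equality class of functions on $E$ is the vertex set of a $G$-tree with finite edge stabilizers.

- Arbitrary stabilizers lead to cubings, that is, to discrete median algebras. This is the theorem of SAGEEV [1995], which ROLLER [1998], Theorem 11.5, extends as follows. A group $G$ has a subgroup $K$ with $e(G,K)>1$ iff it acts with unbounded orbits on a discrete median algebra with one orbit of hyperplanes.

In the second statement one cannot ask for a tree, as the $(2,3,7)$ triangle group shows. Actions on trees have a special feature: the stabilizer of every proper half space is *elliptic*, meaning that it has bounded orbits. For a $K$-almost invariant set $A$ the corresponding condition is $A=KAK$, and KROPHOLLER-ROLLER [1989] conjectured that it forces a splitting. Roller's list of open problems ends with this conjecture and with the request for an Almost Stability Theorem with infinite stabilizers.

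Special cases are due to DUNWOODY-ROLLER [1993] and HAGEN-TOUIKAN [2019], among others. DUNWOODY [2016] proposed solutions to both problems, but the argument has a gap, see DUNWOODY [2022]. Very recently PETROSYAN [2026] proved the conjecture for finitely generated groups. His theorem produces one splitting. We show that the whole action can be replaced by a tree, and that this holds for every group.

**Theorem A.** *Let a group $G$ act on a discrete median algebra $M$ so that the stabilizer of every proper half space is elliptic. Then there is a $G$-tree $T$ with the following properties.*

*(i) A subgroup of $G$ fixes a vertex of $T$ iff it is elliptic on $M$.*

*(ii) Every edge stabilizer is virtually contained in the stabilizer of a proper half space.*

Nothing is assumed about the size of $G$, the dimension of $M$ or the number of orbits. To my knowledge the theorem is new even for finitely generated groups. Its first two consequences address Roller's two problems.

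**Theorem B.** *Let $K\le G$ and $A=AK\subseteq G$. Suppose that $A+Ag$ is $K$-finite for all $g\in G$, but that neither $A$ nor $G\smallsetminus A$ is $K$-finite. Then $G$ acts on a tree without a fixed vertex, so that $K$ fixes a vertex and every edge stabilizer is virtually contained in a conjugate of $K$.*

*Hence $G$ splits over a subgroup commensurable with a subgroup of $K$, or $G$ is the union of a strictly ascending sequence of subgroups, each virtually contained in a conjugate of $K$.*

The second alternative is needed already for countably infinite locally finite groups and $K=1$.

**Theorem C.** *Let $E$ be a $G$-set, $Z$ a nonempty set and $W\subseteq Z^E$ a $G$-stable almost equality class. If every $G_e$ fixes a point of $W$, then $W$ is a $G$-retract of the vertex set of a $G$-tree in which every edge stabilizer is virtually contained in some $G_e$.*

The third consequence is the Stallings–Swan Theorem for Bredon cohomology, which is Conjecture 1.7 in GRANT-MEIR-PATCHKORIA [2022]. Previously known cases include the trivial family (Stallings, Swan), the finite subgroups (Dunwoody), and the virtually cyclic subgroups of countable groups (Degrijse); see that paper for references.

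**Theorem D.** *Let $G$ be any group and $\mathscr F$ any nonempty family of subgroups closed under conjugation and passage to subgroups. Then $\operatorname{cd}_{\mathscr F}G\le 1$ iff some $G$-tree is a model for $E_{\mathscr F}G$.*

### CONTENTS

§1 restates Theorem A for cubes and introduces admissible trees. §2 proves it for groups generated by finitely many elements and elliptic subgroups. §3 establishes chain conditions for vertex stabilizers. These are used in §4 to treat countably many generators, and §5 completes the proof by transfinite induction. §6 contains the applications.

### NOTATION

We write $\mathscr PE$ for the power set and $a+b$ for the symmetric difference. Two sets or functions are *almost equal* if they differ in finitely many places. A subset of $G$ is *$K$-finite* if it lies in finitely many cosets $Kg$. A subgroup $P$ is *virtually contained* in $Q$ if $P\cap Q$ has finite index in $P$. Groups act on trees without inversions. Maps from or to a tree are maps of its vertex set.

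## §1. Cubes and Trees

Let $E$ be a $G$-set. A *$G$-cube* is a $G$-stable almost equality class $V\subseteq\mathscr PE$, and the elements of $E$ are its *coordinates*. With the Boolean median $m$ and the metric $d(v,w)=|v+w|$ it is a discrete median algebra.

By ROLLER [1998], Theorem 11.9, a group with a bounded orbit in a discrete median algebra has a finite orbit. In a cube, the intersection of the members of a finite orbit is a fixed point. So a subgroup is elliptic on $V$ iff it fixes a point. We call $V$ *anchored* if every $G_e$, $e\in E$, is elliptic.

**1.1. Theorem.** *For every anchored $G$-cube $V$ there is a $G$-tree with the same elliptic subgroups.*

**1.2. Remark.** Given such a tree $T$, choose a $G$-map $\psi\colon T\to V$ and collapse every edge whose ends have the same image. The elliptic subgroups do not change. Now each edge stabilizer fixes two distinct points $v,w\in V$, so it permutes the finite set $v+w$ and is virtually contained in some $G_e$. We always take the tree of Theorem 1.1 in this form.

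Theorem A follows. Let $E$ be the set of proper half spaces of $M$. Sending a point to the set of half spaces containing it embeds $M$ in an anchored $G$-cube and doubles distances. □

Until the end of §5 we fix an anchored $G$-cube $V$ and a base point $o\in V$. *Elliptic* without qualification means elliptic on $V$. For $L\le G$ put
$$E(L):=\bigcup_{g\in L}(o+go).$$
This set is $L$-invariant, and $L$ fixes $o\smallsetminus E(L)$. If $L$ is generated by subgroups $L_i$, then $E(L)=L\bigcup_i E(L_i)$.

### ADMISSIBLE TREES

An $L$-tree is *admissible* if its edge stabilizers are elliptic and every elliptic subgroup of $L$ fixes a vertex. It is *exact* if moreover its vertex stabilizers are elliptic. We call $L$ *arboreal* if it has an exact tree, so our goal is to show that $G$ is arboreal. A *factor* of $L$ is a vertex stabilizer in an admissible $L$-tree.

Similarly, an $L$-cube $U$ is *admissible* if its coordinate stabilizers are elliptic and every elliptic subgroup of $L$ fixes a point of $U$. Such a cube is anchored, and a tree provided for it by Theorem 1.1 is admissible. A non elliptic subgroup fixes at most one point of an admissible tree or cube. Admissibility and exactness survive restriction to subgroups.

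Let $R$ be an admissible $L$-tree. For one vertex $r$ in each orbit choose an admissible $L_r$-tree $T_r$. We can *blow up* $R$: replace $r$ by $T_r$ equivariantly, and attach each edge at $r$ to a vertex of $T_r$ fixed by its stabilizer. The result is an admissible $L$-tree whose vertex stabilizers are the conjugates of those of the $T_r$.

**1.3. Lemma.**

*(i) A factor of a factor of $L$ is a factor of $L$.*

*(ii) If all vertex stabilizers of some admissible $L$-tree are arboreal, then so is $L$.*

*(iii) Let $L$ be arboreal. Every elliptic subgroup of $L$ is a factor. If $K$ is any factor, then every exact $K$-tree $S$ is a subtree of an exact $L$-tree, with $L_s=K_s$ for all vertices $s$ of $S$.*

*Proof.* To make an elliptic subgroup $Q$ a factor, attach an orbit $L/Q$ of leaves to an exact tree. The other assertions are obtained by blowing up. □

A subgroup is of *finite type* (*countable type*) if it is generated by finitely (countably) many elements and elliptic subgroups. It then has the same property when ellipticity is measured in any admissible cube.

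**1.4. Lemma.** *Let $L$ be of finite type.*

*(i) Let $X$ be an $L$-set in which every elliptic subgroup of $L$ fixes a point. Then every $x\in X$ lies in a connected $L$-graph with vertices in $X$ and finitely many orbits of edges.*

*(ii) $E(L)$ consists of finitely many $L$-orbits. In an admissible $L$-tree, the subtree spanned by a vertex orbit has finitely many orbits of edges.*

*(iii) Every factor of $L$ is of finite type.*

*Proof.* For (i), join $x$ to $gx$ for each generating element $g$, and to a fixed point of each generating elliptic subgroup. Then take all $L$-translates of these edges. Part (ii) follows from (i).

For (iii) let $K=L_r$, where $r$ is a vertex of an admissible tree $R$. Take a graph $\Gamma$ as in (i) with $X=V$, and an $L$-map $\phi$ from its vertices to $R$. For each component of $R-r$, identify all vertices of $\Gamma$ that are mapped into it, and discard loops. This gives a connected $K$-graph. Its vertex stabilizers fix a point of $V$ or an edge of $R$, so they are elliptic. Its edges come from edges $xy$ of $\Gamma$ with $r\in[\phi x,\phi y]$, and these form finitely many $K$-orbits. Hence $K$ is generated by finitely many vertex stabilizers and finitely many elements. □

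## §2. Groups of Finite Type

**2.1. Theorem.** *If $G$ is of finite type, then $G$ is arboreal.*

In this section $G$ is of finite type. We fix a connected $G$-graph $\Gamma$ with finitely many orbits of edges and with vertex set $W$, where $o\in W\subseteq V$.

### RESOLVING CUTS

Give $\mathscr PE$ the product topology. A *cut* is a clopen set $A\subseteq\mathscr PE$, that is, a set depending on finitely many coordinates. Its complement is $A^*$. We say that $A$ *divides* a set if both $A$ and $A^*$ meet it.

Call $X\subseteq G$ *bounded* if $Xo$ is bounded. A cut $A$ is *small* on $L\le G$ if $\{g\in L\mid go\in A\}$ is bounded. It is *trivial* on $L$ if $A$ or $A^*$ is small on $L$.

In this definition $o$ may be replaced by any $v\in V$. Indeed, if $A$ separates $go$ from $gv$, then $g^{-1}e\in o+v$ for one of the finitely many coordinates $e$ on which $A$ depends. This confines $g$ to finitely many cosets $G_eg_i$, which form a bounded set. In particular, $A$ is small on $L$ iff $gA$ is small on $gLg^{-1}$.

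An admissible $L$-tree *resolves* $A$ if $A$ is trivial on all its vertex stabilizers. If such a tree exists, then $A$ is *$L$-resolvable*. A family of cuts is *discrete* if any two points of $V$ are separated by only finitely many members. A cut $A$ is *$L$-discrete* if its orbit $LA$ is discrete.

**2.2. Lemma.** *Let $L\le G$ be of finite type.*

*(i) The $L$-resolvable cuts form an $L$-invariant Boolean algebra, which contains the cuts that are trivial on $L$.*

*(ii) If all members of a discrete $L$-invariant family are $L$-resolvable, then a single tree resolves them all.*

*(iii) Let $A$ be $L$-discrete and $R$ an admissible $L$-tree. If $A$ is $P$-resolvable for every vertex stabilizer $P$ of $R$, then $A$ is $L$-resolvable.*

*Proof.* The cuts that are trivial on a given subgroup form a Boolean algebra, and they remain trivial on smaller subgroups. A tree which resolves $A$ resolves all of $LA$. Given two admissible trees, blow up the first by inserting the second at each vertex. The result resolves every cut that either of them resolves. This proves (i), and also (ii) for finitely many orbits.

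In (ii), members that do not divide $Lo$ are trivial on $L$. The others form finitely many orbits, by discreteness and Lemma 1.4(i).

In (iii), conjugation shows that every member of $LA$ is $P$-resolvable for every $P$. As $P$ is of finite type, (ii) gives a $P$-tree resolving $LA$. Blow up $R$ with these trees. □

### BOUNDARY RANK

Let $\mathscr E$ be the closure in $\mathscr PE\times\mathscr PE$ of the set of ordered pairs of adjacent vertices of $\Gamma$. We call its elements *edges*, and write $\mathscr E^{(r)}$ for its $r$-th derived set. For a cut $A$ put
$$\delta A:=\mathscr E\cap(A\times A^*).$$
This is a compact open subset of $\mathscr E$. Note that an edge of $\delta(A\cap B)$ starts in $A\cap B$ and belongs to $\delta A$ or $\delta B$.

The edges $xy$ of $\Gamma$ with a given coordinate $e$ in $x+y$ form finitely many orbits under the elliptic group $G_e$. Hence the edges of $\Gamma$ in $\delta A$ lie in a ball of the cube $V\times V$. A ball of radius $n$ is closed, and its accumulation points lie in the concentric ball of radius $n-1$. Therefore $\delta A\subseteq V\times V$, and $\delta A$ misses $\mathscr E^{(r)}$ for large $r$.

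Suppose $\delta A\ne\varnothing$. The *rank* of $A$ is the largest $r$ for which $\delta A\cap\mathscr E^{(r)}$ is nonempty. This intersection is compact and discrete, hence finite. Its elements are the *top edges* of $A$, and $\partial A\subseteq V$ denotes the finite set of their ends. Put
$$\mu(A):=(\text{rank of }A,\ \text{number of top edges of }A),$$
ordered lexicographically. Then $\mu(gA)=\mu(A^*)=\mu(A)$, $\partial(gA)=g\,\partial A$ and $\partial A^*=\partial A$.

If $\delta A=\varnothing$, then $A$ does not divide $W$, so it is trivial on every subgroup. In this case put $\mu(A):=(-1,0)$ and $\partial A:=\varnothing$.

We call $A\cap B$ a *far corner* if $\partial A\not\subseteq B$ and $\partial B\not\subseteq A$.

**2.3. Lemma.** *The far corners of pairs from a discrete family form a discrete family. In particular, a far corner of two $L$-discrete cuts is $L$-discrete.*

*Proof.* Fix $x,y\in V$. Suppose that a far corner $A\cap B$ contains $x$ but not $y$, say $y\notin A$. There are finitely many possibilities for $A$. For each of them, $B$ separates $x$ from a point of the finite set $\partial A$. So there are finitely many possibilities for $B$. □

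We need the structure tree theorem of DICKS-DUNWOODY [1989], II.2.20 and II.2.21, in the following form.

**2.4. Theorem.** *Let $N$ be a connected $L$-graph and $n\ge1$. There are an $L$-tree $T$ and an $L$-map $\nu$ from the vertices of $N$ to $T$ with the following properties. The preimage of each half tree has finite nonempty coboundary. Every vertex set with at most $n$ coboundary edges is a finite Boolean combination of such preimages.* □

**2.5. Proposition.** *If $L\le G$ is of finite type, then every $L$-discrete cut is $L$-resolvable.*

*Proof.* Among all counterexamples $(L,A)$ choose one with least $\mu(A)$. Let $r\ge0$ be the rank of $A$. Put $\mathscr A:=LA\cup LA^*$. No member of this discrete family is $L$-resolvable.

**Step 1.** *If $B,B'\in\mathscr A$ and $B'$ divides $\partial B$, then $B$ divides $\partial B'$.*

Otherwise, replacing $B$ by $B^*$ if necessary, we have $B\cap\partial B'=\varnothing$. Both $B\cap B'$ and $B\cap B'^*$ are far corners, and their ranks are at most $r$.

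An edge of $\mathscr E^{(r)}$ that starts in $B$ is not a top edge of $B'$ or $B'^*$, so both its ends lie on the same side of $B'$. Thus the boundary edges in $\mathscr E^{(r)}$ of either corner are top edges of $B$ lying on the corresponding side of $B'$. As $B'$ divides $\partial B$, both sides contain top edges of $B$. Hence both corners have smaller $\mu$ than $A$. They are resolvable by minimality, and so is their union $B$, a contradiction.

Call $B,B'\in\mathscr A$ *linked* if $B'$ divides $\partial B$. This relation is symmetric, and by discreteness each member is linked to only finitely many others.

If $B$ and $B'$ are not linked, then after passing to complements we have $B\cap\partial B'=\varnothing=B'\cap\partial B$. The far corner $B\cap B'$ contains no end of a top edge of $B$ or $B'$, so its rank is less than $r$. Let $\mathscr C$ be the family of all these corners. It is $L$-invariant, and discrete by Lemma 2.3.

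**Step 2.** *We may assume that every $C\in\mathscr C$ is small on $L$.*

By minimality and Lemma 2.2(ii), some admissible $L$-tree resolves all of $\mathscr C$. By Lemma 2.2(iii), this tree has a vertex stabilizer $P$ for which $A$ is not $P$-resolvable. Then $(P,A)$ is again a minimal counterexample. Replace $L$ by $P$, and shrink $\mathscr A$ and $\mathscr C$ accordingly.

Now every $C\in\mathscr C$ is trivial on $L$. It lies in some $B\in\mathscr A$, and $B^*$ is not small on $L$. Hence $C$ is small on $L$.

**Step 3.** *No member of $\mathscr C$ meets $X:=L\,\partial A$.*

Suppose that $C\in\mathscr C$ meets $\partial B$, where $B\in\mathscr A$. As $C$ is open and $\partial B$ lies in the closure of $W$, the cut $C$ meets $W$. It does not contain $W$, because it lies in a member of $\mathscr A$. So $\partial C\neq\varnothing$. Replacing $B$ by $B^*$ if necessary, we may assume $\partial C\not\subseteq B$. Then $B\cap C^*$ is a far corner.

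Since $C$ has rank less than $r$, it does not separate the ends of any top edge of $B$. So it contains both ends of one of them, and $\mu(B\cap C^*)<\mu(A)$. Therefore $B\cap C^*$ is resolvable. As $B\cap C$ is small, $B$ is resolvable, a contradiction.

**Step 4.** *Construction of a tree.*

The traces $B\cap X$ of the members of $\mathscr A$ are proper subsets of $X$. Together with $\varnothing$ and $X$ they form a poc set with a discrete representation. Let $N$ be the associated median graph and $\iota\colon X\to N$ the canonical $L$-map (ROLLER [1998], Proposition 9.8). The half spaces of $N$ correspond to the traces.

By Step 3, unlinked members have nested traces. So each hyperplane of $N$ is transverse to only finitely many others. An edge crossing a given hyperplane is determined by its position relative to the transverse ones. Hence every half space of $N$ has finite coboundary. Apply Theorem 2.4, with $n$ the size of the coboundary of the half space belonging to $A$, to get $\nu\colon N\to T$.

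We check that $T$ is admissible. An edge stabilizer preserves a finite nonempty set of edges of $N$, hence a finite nonempty set of traces. Only finitely many members of $\mathscr A$ have a given trace. So the stabilizer preserves a finite nonempty union of sets $\partial B\subseteq V$, and is elliptic.

Next let $Q\le L$ fix $w\in V$, and let $x\in X$. For $q\in Q$, the number of members of $\mathscr A$ separating $x$ from $qx$ is at most twice the number separating $x$ from $w$. So $Q$ has a bounded orbit in $N$, and hence a finite one. It therefore fixes a vertex of $T$.

Finally let $t$ be a vertex of $T$ and $Y$ a half tree not containing $t$. The set $\{g\in L_t\mid g\,\nu\iota(x)\in Y\}$ lies in a single coset of the stabilizer of the edge at $t$ that leads to $Y$. So it is bounded. Since $A\cap X$ is a finite Boolean combination of preimages of half trees, $A$ is trivial on $L_t$. Thus $T$ resolves $A$, which is the final contradiction. □

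*Proof of Theorem 2.1.* The cuts $H_e:=\{v\mid e\in v\}$ form a discrete $G$-invariant family. By Proposition 2.5 and Lemma 2.2(ii), one admissible $G$-tree resolves them all. Let $P$ be a vertex stabilizer of this tree. It is of finite type. Suppose that it is not elliptic.

Then exactly one of $H_e$ and $H_e^*$ is small on $P$. The set $\xi:=\{e\mid H_e^*\text{ is small on }P\}$ is $P$-invariant. The sets
$$O_e:=\{v\in Po\mid e\in v+\xi\}$$
are bounded, are permuted by $P$, and are empty for $e\notin E(P)$. By Lemma 1.4(ii) their diameters have a common bound $n$.

Choose $x,y,z\in Po$ at pairwise distances greater than $n$. No $O_e$ contains two of them, so $\xi=m(x,y,z)\in V$. Thus $P$ has a fixed point, a contradiction. Hence the tree is exact. □

**Notes.** The plan of Proposition 2.5 is due to PETROSYAN [2026]: minimize a boundary rank and a count of top rank pieces, avoid certain corners, and apply Theorem 2.4 to a complex with finite hyperplanes. He defines the rank by commensurability classes of subgroups. The derived sets used here come from ROLLER [1998], 11.7–11.9. What is added is the induction on resolvability over all subgroups of finite type, which gives an exact tree instead of one splitting. Lemma 2.3 is a form of the corner argument of KROPHOLLER [1993]. The median trick in the last proof is Roller's Remark 11.19.

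## §3. Factors

Our first lemma makes a suitable subgroup into a point stabilizer.

**3.1. Lemma.** *Let $H\le L\le G$, with $H$ not elliptic. Let $D\supseteq E(H)$ be an $H$-invariant subset of $E$ such that $gD\cap D=\varnothing$ for all $g\in L\smallsetminus H$. Then there is an admissible $L$-cube $U$ with a point $c$ such that $L_c=H$. Moreover, every point stabilizer of $U$ is elliptic or conjugate in $L$ to a subgroup of $H$.*

*Proof.* Call the sets $gD$, $g\in L$, *blocks*. The new coordinates are the elements of $E\smallsetminus LD$ and the pairs $(b,v\cap b)$, where $b$ is a block and $v\in V$. Define an injective $L$-map on $V$ by
$$\sigma(v):=(v\smallsetminus LD)\ \sqcup\ \{(b,v\cap b)\mid b\text{ a block}\}.$$
Its image lies in one almost equality class $U$. The stabilizer of $(D,v\cap D)$ lies in $H$ and fixes the point $(v\cap D)\cup(o\smallsetminus D)$ of $V$. Hence $U$ is admissible.

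The point $c:=\sigma(o)\smallsetminus\{(D,o\cap D)\}$ is fixed by $H$. Its stabilizer preserves $D$, so $L_c=H$.

For $u\in U$, call a block *exceptional* if $u$ does not contain exactly one pair over it. There are finitely many exceptional blocks, and $L_u$ permutes them. If there is none, then $u\in\sigma(V)$ and $L_u$ is elliptic. If there is exactly one, then $L_u$ is conjugate into $H$. If there are two distinct ones, $gD$ and $g'D$, then $L_u$ is virtually contained in $gHg^{-1}\cap g'Hg'^{-1}$. This group fixes the point $(g'o\cap gD)\cup(go\smallsetminus gD)$ of $V$, so $L_u$ is elliptic. □

Let $H$ be a non elliptic subgroup of finite type. A subgroup $L\ge H$ of finite type is *rigid over $H$* if no proper factor of $L$ contains $H$. Equivalently, whenever $H$ fixes a vertex of an admissible $L$-tree, so does $L$. This vertex is then unique. Hence two subgroups that are rigid over $H$ generate a third. Also, if $L$ is rigid over $K$ and $K$ is rigid over $H$, then $L$ is rigid over $H$.

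We shall use the following observation.

(**Rig**) *If $L$ is rigid over $H$, and $H$ fixes a point $u$ of an admissible $L$-cube $U$, then $L$ fixes $u$.*

Indeed, Theorem 2.1 applied to $U$ gives an admissible $L$-tree with the same elliptic subgroups as $U$. So $L$ fixes a point of $U$, and $u$ is the only point that $H$ fixes.

**3.2. Proposition.** *Let $H\le L$ be of finite type, with $H$ not elliptic. Then some factor of $L$ contains $H$ and is rigid over $H$.*

*Proof.* Consider triples $(K,T,S)$. Here $K\ge H$ is a factor of $L$, $T$ is an exact $K$-tree, and $S\subseteq T$ is an $H$-invariant subtree with finitely many $H$-orbits of edges. Such triples exist by Theorem 2.1 and Lemma 1.4. Choose one that minimizes the number of $H$-orbits of edges of $S$. Subject to this, maximize the number of $K$-orbits of edges that meet $S$.

Let $K_1$ be generated by the $g\in K$ for which $gS$ and $S$ share an edge. It contains $H$, because $S$ has an edge. The union $Y:=K_1S$ is a subtree, and $gY$ shares no edge with $Y$ when $g\in K\smallsetminus K_1$.

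Replace every translate of $Y$ in $T$ by the cone on its vertex set. The result is an admissible $K$-tree in which $K_1$ is the stabilizer of a cone point. So $K_1$ is a factor of $L$, and $(K_1,T,S)$ is an equally good triple. We may therefore assume $K=K_1$.

We claim that $K$ is rigid over $H$. Let $R$ be an admissible $K$-tree in which $H$ fixes a vertex $r$, and put $K':=K_r$. Then $(K',T,S)$ is a triple. By maximality, edges of $S$ in the same $K$-orbit lie in the same $K'$-orbit. As $K=K_1$, it remains to prove that $K_\epsilon\le K'$ for every edge $\epsilon$ of $S$.

Suppose that this fails for $\epsilon$, and choose a $K$-map $\phi\colon T\to R$. The fixed tree of $K_\epsilon$ in $R$ misses $r$. So $\phi$ sends both ends of $\epsilon$ into one component of $R-r$, and the same is true for every edge in $K'\epsilon$.

Collapse the edges $K'\epsilon$ of $T$. The $K'$-stabilizer of a collapsed subtree preserves a component of $R-r$, so it fixes an edge of $R$ and is elliptic. We obtain an exact $K'$-tree in which the image of $S$ has fewer $H$-orbits of edges. This contradicts minimality. □

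**3.3. Proposition.** *Every subgroup $H$ of finite type lies in a subgroup $K$ of finite type which is a factor of every subgroup of finite type containing $K$.*

*Proof.* If $H$ is elliptic, take $K=H$ and use Lemma 1.3(iii) and Theorem 2.1. Otherwise let $K$ be the union of the directed family of subgroups that are rigid over $H$. The main point is that $K$ is of finite type.

Put $D:=E(H)$, and let $e_1,\dots,e_k$ represent its $H$-orbits. Let $L$ be rigid over $H$. Deleting the coordinates $LD$ from $V$ leaves an admissible $L$-cube, in which $H$ fixes $o\smallsetminus LD$. By (Rig) so does $L$, that is, $E(L)\subseteq LD$. Consequently $K$ fixes $o\smallsetminus KD$.

Each $K_{e_i}$ fixes a point $w_i\in V$. After changing $w_i$ outside $KD$, we may assume that $o+w_i\subseteq KD$. Choose $L$ rigid over $H$ and so large that

- $o+w_i\subseteq LD$ for all $i$, and
- $e_j\in Le_i$ whenever $e_j\in Ke_i$.

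Put $H_1:=\langle L,K_{e_1},\dots,K_{e_k}\rangle$ and $D_1:=H_1D$. The group $H_1$ is of finite type. For $g\in K_{e_i}$ we have $o+go=(o+w_i)+g(o+w_i)\subseteq D_1$. Hence $E(H_1)\subseteq D_1$.

Suppose that $g\in K$ and $gD_1$ meets $D_1$. Then $ghe_i=h'e_j$ with $h,h'\in H_1$, and $e_j=le_i$ with $l\in L$. So $(h'l)^{-1}gh\in K_{e_i}$, and $g\in H_1$.

Lemma 3.1 now provides an admissible $K$-cube with a point $c$ whose stabilizer is $H_1$. By (Rig), every subgroup that is rigid over $H$ fixes $c$. Thus $K=H_1$ is of finite type. Being a union of subgroups rigid over $H$, it is itself rigid over $H$.

Finally let $L'\ge K$ be of finite type. By Proposition 3.2, some factor of $L'$ is rigid over $K$. That factor is rigid over $H$, so it equals $K$. □

## §4. Groups of Countable Type

**4.1. Proposition.** *Let $G$ be of countable type, and let $Q_1,Q_2,\dots$ be elliptic subgroups. Then there is a $G$-tree with countably many orbits of edges and with elliptic vertex stabilizers, in which every $Q_i$ and every finitely generated elliptic subgroup fixes a vertex.*

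*Proof.* By Proposition 3.3, $G$ is the union of subgroups $K_1\le K_2\le\dots$ of finite type such that $Q_n\le K_n$ and $K_n$ is a factor of $K_{n+1}$. Theorem 2.1 and Lemma 1.3(iii) give exact $K_n$-trees $T_1\subseteq T_2\subseteq\dots$, in which a vertex keeps the stabilizer it has when it first appears. In their union take the subtree spanned by a $G$-orbit. By Lemma 1.4(ii) it has countably many orbits of edges. □

This tree need not be exact, because an elliptic subgroup might lie in no $K_n$. The next result shows that countably many $Q_i$ suffice to control all elliptic subgroups.

**4.2. Proposition.** *If $G$ is of countable type, then there is a countable union of $G$-orbits in $V$ in which every elliptic subgroup fixes a point.*

*Proof.* We may assume that $G$ is not elliptic. The set $E(G)$ has countably many orbits, and $G$ fixes $o\smallsetminus E(G)$. So we may discard the other coordinates and assume $E=E(G)$. Proposition 4.1 then gives a tree $T$ together with $G$-maps
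$$\psi\colon T\to V,\qquad \ell\colon E\to T.$$

For an edge $\epsilon=tt'$ of $T$ put $\Delta(\epsilon):=\psi(t)+\psi(t')$. Write $\epsilon\to\epsilon'$ if, for some $e\in\Delta(\epsilon)$, the edge $\epsilon'$ lies in the subtree spanned by $\epsilon$ and $\ell(e)$. Only finitely many arrows leave each edge.

The edges that can be reached from $\epsilon$ along arrows, including $\epsilon$ itself, form a countable subtree $S(\epsilon)$. Let $\overline\Delta(\epsilon)$ be the union of the sets $\Delta(\epsilon')$ over its edges, and put
$$V(\epsilon):=\{v\in V\mid v+\psi(t)\subseteq\overline\Delta(\epsilon)\},$$
where $t$ is a vertex of $S(\epsilon)$. The choice of $t$ does not matter. The set $V(\epsilon)$ is countable, and $V(g\epsilon)=gV(\epsilon)$. So the union of all $V(\epsilon)$ consists of countably many orbits. It contains $\psi(T)$.

It remains to treat a subgroup $P$ that fixes some $v\in V$ but no vertex of $T$. We show that $v$ lies in some $V(\epsilon)$.

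Every finitely generated subgroup of $P$ fixes a vertex. Hence there is a ray $t_0,t_1,\dots$ such that each element of $P$ fixes all but finitely many $t_n$. Let $\epsilon_n:=t_nt_{n+1}$, and let $B_n$ be the half tree of $\epsilon_n$ containing $t_n$. For each $n$ some $g\in P$ moves $t_n$. For such a $g$, the half tree $gB_n$ is disjoint from $B_n$ and from the ray. Put $F_n:=v+\psi(t_n)$, so that
$$F_n=F_0+\Delta(\epsilon_0)+\dots+\Delta(\epsilon_{n-1}).$$

CASE 1: *For infinitely many $n$ there is no $i<n$ with $\epsilon_i\to\epsilon_n$.*

Choose such an $n$ with $\ell(F_0)\subseteq B_n$. Then $\ell(F_n)\subseteq B_n$. If $F_n$ is empty we are done. Otherwise take $g\in P$ moving $t_n$. The sets $F_n$ and $gF_n$ are disjoint, and
$$F_n+gF_n=\psi(t_n)+\psi(gt_n).$$
So $F_n$ is covered by the sets $\Delta(\epsilon)$, where $\epsilon$ runs along the path from $t_n$ to $gt_n$. This path begins with $\epsilon_n$. Let $\epsilon$ be its last edge for which $\Delta(\epsilon)$ meets $F_n$. Since $\ell(F_n)\subseteq B_n$, there is an arrow from $\epsilon$ to every earlier edge of the path. Hence $v\in V(\epsilon)$.

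CASE 2: *For all large $n$ there is an $i<n$ with $\epsilon_i\to\epsilon_n$.*

König's Lemma gives $n_1<n_2<\dots$ with $\epsilon_{n_1}\to\epsilon_{n_2}\to\cdots$. As $S(\epsilon_{n_k})$ is a subtree, it contains every $\epsilon_i$ with $i\ge n_k$. Shorten the ray so that $n_1=0$. We claim that $F_0\subseteq\overline\Delta(\epsilon_0)$, which means that $v\in V(\epsilon_0)$.

Suppose that $e\in F_0\smallsetminus\overline\Delta(\epsilon_0)$. Then $e\in F_n$ for all $n$. Each element of $P$ preserves $F_n$ for large $n$, so
$$Pe\subseteq F_0\cup\bigcup_i\Delta(\epsilon_i).$$
Choose $n=n_k$ with $\ell(e)\in B_n$. Then choose $p\ge n$ such that $B_p$ contains the image under $\ell$ of $F_0\cup\Delta(\epsilon_0)\cup\dots\cup\Delta(\epsilon_{n-1})$. Let $g\in P$ move $t_p$. Neither $\ell(ge)$ nor $\ell(g^{-1}e)$ lies in $B_p$. Therefore
$$ge\in\Delta(\epsilon_j)\quad\text{and}\quad g^{-1}e\in\Delta(\epsilon_i)\qquad\text{for some } i,j\ge n.$$
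Now $\ell(ge)$ lies in $gB_n$, which is disjoint from the ray, so $\epsilon_j\to g\epsilon_n$. Also $g\epsilon_i$ lies in $gS(\epsilon_n)=S(g\epsilon_n)$. Thus $g\epsilon_i$ lies in $S(\epsilon_0)$, and $e\in\Delta(g\epsilon_i)\subseteq\overline\Delta(\epsilon_0)$. This is a contradiction. □

**4.3. Theorem.** *If $G$ is of countable type, then $G$ is arboreal.*

*Proof.* Apply Proposition 4.1 to the stabilizers of representatives of the orbits found in Proposition 4.2. □

## §5. Arbitrary Groups

Call $H\le G$ *closed* if $gE(H)\cap E(H)=\varnothing$ for all $g\in G\smallsetminus H$. The trivial subgroup is closed, and so is the union of a chain of closed subgroups. Put
$$V(H):=\{v\in V\mid o+v\subseteq E(H)\}.$$
This set is $H$-invariant. If a subgroup of $H$ fixes $w\in V$, then it also fixes the point $(w\cap E(H))\cup(o\smallsetminus E(H))$ of $V(H)$.

**5.1. Lemma.** *Let $H$ be closed and arboreal, and let $L$ be generated by $H$ and all $G_v$ with $v\in V(H)$. Then $L$ is closed and arboreal, and $H$ is a factor of $L$.*

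*Proof.* For $v\in V(H)$ and $g\in G_v$ we have $o+go=(o+v)+g(o+v)$. Hence $E(L)=LE(H)$, and it follows that $L$ is closed.

Form an $L$-graph $R$ with vertex set $L/H\sqcup LV(H)$ by joining $gH$ to every point of $gV(H)$. It is connected, because all generators of $L$ preserve the component of the vertex $H$.

Consider a path $v_0,g_1H,v_1,\dots,g_kH,v_k$ without backtracking in which the cosets are distinct. The set $v_{i-1}+v_i$ is a nonempty subset of $g_iE(H)$, and these translates are disjoint. So $d(v_0,v_k)\ge k$. This shows that $R$ is a tree and that elliptic subgroups have bounded orbits in it.

Every edge stabilizer fixes a point of $V$, so $R$ is admissible. Its vertex stabilizers are elliptic or conjugate to $H$. Now apply Lemma 1.3(ii). □

**5.2. Lemma.** *Let $H$ be closed and arboreal, and let $x\in G$. Then $H$ is a factor of a closed arboreal subgroup $L$ containing $x$.*

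*Proof.* We construct subgroups $L_0\le L_1\le\dots$, each generated by $H$ and a subgroup of countable type. Start with $L_0:=\langle H,x\rangle$.

By Lemma 1.4(ii) there is a countable set $Z_n$ with $E(L_n)=L_n(E(H)\cup Z_n)$. To obtain $L_{n+1}$, adjoin the following for all $e,e'\in Z_n$:

- the elliptic subgroup $G_e$;
- an element of $G$ carrying $e$ to $e'$, if there is one;
- an element of $G$ carrying $e$ into $E(H)$, if there is one.

As $H$ is closed, $L_{n+1}$ contains every element that carries a point of $E(H)\cup Z_n$ into that same set. Hence it contains every $g$ for which $gE(L_n)$ meets $E(L_n)$. So $L:=\bigcup L_n$ is closed.

If $H$ is elliptic, then $L$ is of countable type, and we are done by Theorem 4.3 and Lemma 1.3(iii).

Otherwise apply Lemma 3.1 with $D=E(H)$, to get $U$ and $c$. With respect to $U$ the group $L$ is of countable type, since $H$ fixes $c$. Theorem 4.3 therefore gives an admissible $L$-tree with the same elliptic subgroups as $U$.

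In this tree $H$ fixes a vertex $t$. The group $L_t$ fixes a point of $U$, which must be $c$. So $L_t=H$. Every non elliptic vertex stabilizer lies in some $gHg^{-1}=L_{gt}$, so its vertex is $gt$. Thus all vertex stabilizers are arboreal, and Lemma 1.3(ii) applies. □

*Proof of Theorem 1.1.* Well order $G=\{x_\alpha\}$. We construct ascending chains of closed subgroups $G_\alpha$ and exact $G_\alpha$-trees $T_\alpha$, in which a vertex keeps the stabilizer it has when it first appears. Start with the trivial group and a single vertex.

Given $G_\alpha$, apply Lemma 5.1 and then Lemma 5.2. We get a closed arboreal subgroup $G_{\alpha+1}$ which has $G_\alpha$ as a factor and contains $x_\alpha$ as well as all $G_v$ with $v\in V(G_\alpha)$. Extend $T_\alpha$ to $T_{\alpha+1}$ by Lemma 1.3(iii).

At a limit ordinal $\lambda$ take unions. Then $G_\lambda$ is closed, and $T_\lambda$ has elliptic vertex stabilizers. An elliptic subgroup of $G_\lambda$ fixes a point $v$ of $V(G_\lambda)=\bigcup_{\alpha<\lambda}V(G_\alpha)$. If $v\in V(G_\alpha)$, then this subgroup lies in $G_v\le G_{\alpha+1}$, so it fixes a vertex of $T_{\alpha+1}$. Hence $T_\lambda$ is exact.

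Eventually $G_\alpha=G$. This proves Theorem 1.1, and with it Theorem A. □

**Notes.** The division into a finite, a countable and a transfinite stage, and the notion of a closed subgroup, follow the proof of the Almost Stability Theorem in DICKS-DUNWOODY [1989], Chapter III; see also DICKS [2018]. That proof makes essential use of finite stabilizers. Here its countable stage is replaced by Propositions 3.2, 3.3 and 4.2.

## §6. Applications

### SPLITTINGS

*Proof of Theorem B.* Put $B:=A^{-1}$. Then $KB=B$, and each $B+gB$ meets only finitely many cosets in $G/K$. Let $E$ be the $G$-set of pairs $(c,s)$ with $c\in G/K$ and $s\subseteq c$. For $S\subseteq G$ put
$$\sigma(S):=\{(c,S\cap c)\mid c\in G/K\}.$$
Then $g\sigma(S)=\sigma(gS)$, and the almost equality class $V$ of $\sigma(B)$ is a $G$-cube. The group $K$ fixes $\sigma(B)$. Coordinate stabilizers are conjugate into $K$, so $V$ is anchored.

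Suppose that $G$ fixes $v\in V$. The set $G/K$ is infinite, and $v$ contains exactly one pair over almost every coset. By transitivity this holds over every coset. So $v=\sigma(S)$ with $S$ invariant under $G$, that is, $S=\varnothing$ or $S=G$. Then $A$ or its complement is $K$-finite, contrary to hypothesis. Theorem 1.1 now gives the tree.

If some element acts hyperbolically, then $G$ splits over the stabilizer of an edge on its axis. Otherwise $G$ fixes an end, and is the ascending union of the stabilizers of the edges along a ray. □

### ALMOST STABILITY

*Proof of Theorem C.* Identifying functions with their graphs embeds $W$ in an anchored $G$-cube $V\subseteq\mathscr P(E\times Z)$. Fix $z_0\in Z$. Send $v\in V$ to the function whose value at $e$ is $z$ if $(e,z)$ is the only element of $v$ over $e$, and $z_0$ if there is no such $z$. This is a $G$-map $V\to W$.

So Theorem 1.1 gives a tree $T$ with $G$-maps $\phi\colon W\to T$ and $\psi\colon T\to W$. Attach each $w\in W$ to $\phi(w)$ as a leaf, and extend $\psi$ by the identity on $W$. Then collapse edges as in Remark 1.2. □

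DICKS-DUNWOODY [2007] show that a $G$-retract of the vertex set of a $G$-tree with finite edge stabilizers is itself such a vertex set. Thus Theorem C contains the classical Almost Stability Theorem.

### COHOMOLOGICAL DIMENSION ONE

Recall that $\operatorname{cd}_{\mathscr F}G$ is the projective dimension of the constant module $\underline{\mathbb Z}$ over the orbit category of $\mathscr F$. The free modules have the form $G/H\mapsto\mathbb Z[Y^H]$, where $Y$ is a $G$-set with stabilizers in $\mathscr F$. A $G$-tree is a model for $E_{\mathscr F}G$ iff the subgroups that fix a vertex are exactly the members of $\mathscr F$.

We use Theorem 1.6 of GRANT-MEIR-PATCHKORIA [2022]: *a finite group has cohomological dimension at least $2$ with respect to every family of proper subgroups.*

*Proof of Theorem D.* The chain complex of a tree model is a free resolution of length one. Conversely, assume $\operatorname{cd}_{\mathscr F}G\le1$, and put $\Omega:=\bigsqcup_{H\in\mathscr F}G/H$. The free module on $\Omega$ maps onto $\underline{\mathbb Z}$ with projective kernel. Evaluating at $G/1$, we obtain a decomposition of $G$-modules
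$$\mathbb ZY=I\oplus J,$$
where $I$ is the augmentation kernel of $\mathbb Z\Omega$ and $Y$ is a $G$-set with stabilizers in $\mathscr F$.

Let $\Omega_1\subseteq\mathbb Z\Omega$ consist of the elements of augmentation $1$. Then $W:=\Omega_1\times J$ is an affine $G$-space over $\mathbb ZY$, in which every member of $\mathscr F$ fixes a point. After choosing an origin we have $W=\mathbb ZY$, with an action $g\cdot w=gw+b(g)$.

Let $G$ act on $E:=Y\times\mathbb Z$ by $g(y,n):=(gy,\,n+b(g)(gy))$. Then
$$\sigma(w):=\{(y,n)\mid n\le w(y)\}$$
defines a $G$-map from $W$ into a $G$-cube $V$. This cube is anchored, since its coordinate stabilizers belong to $\mathscr F$. There is also a $G$-map $V\to W$. It sends $v$ to the unique $w$ such that, over each $y$, the sets $v\smallsetminus\sigma(w)$ and $\sigma(w)\smallsetminus v$ have equally many elements.

By Theorem 1.1 there is a $G$-tree in which every member of $\mathscr F$ fixes a vertex, and in which every vertex stabilizer $P$ fixes a point of $W$. It remains to show that $P\in\mathscr F$.

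The group $P$ fixes an element of $\Omega_1$ and permutes its finite nonempty support. So $P$ has a normal subgroup $N\in\mathscr F$ of finite index. Let
$$\overline{\mathscr F}:=\{H/N\mid N\le H\le P,\ H\in\mathscr F\}.$$
Evaluating modules at the orbits $G/H$ with $H/N\in\overline{\mathscr F}$ is an exact functor to modules over the orbit category of $(P/N,\overline{\mathscr F})$. It preserves $\underline{\mathbb Z}$, and takes the free module on a $G$-set $Y'$ to the free module on its set of $N$-fixed points. Hence $\operatorname{cd}_{\overline{\mathscr F}}(P/N)\le1$. By the theorem quoted above, $P/N\in\overline{\mathscr F}$. Thus $P\in\mathscr F$. □

### FINITE EXTENSIONS

**6.1. Corollary.** *Let $N$ be a normal subgroup of finite index in $G$. Let $S$ be an $N$-tree whose family of elliptic subgroups is invariant under conjugation by $G$. Then there is a $G$-tree on which $N$ has the same elliptic subgroups as on $S$.*

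*Proof.* The group $G$ acts on the coinduced median algebra $M$. This is a product of $|G:N|$ copies of $S$, on which $N$ acts through conjugation by coset representatives. A subgroup of $N$ that is elliptic on one factor is elliptic on all. The stabilizer of a proper half space of $M$ has a subgroup of finite index in $N$-action fixing an edge of one factor, namely its intersection with $N$. So it is elliptic on $M$, and Theorem A applies. □

**Notes.** Corollary 6.1 is a Nielsen realization theorem for deformation spaces of trees. For earlier cases see GUIRARDEL-LEVITT [2007], Corollary 8.4, on solvable finite groups, and HENSEL-KIELAK [2018] on free products.

## Open Problem

In Theorem C, can the tree be chosen so that its vertex set is exactly $W$? I have not been able to decide this. It does not follow formally: DICKS-DUNWOODY [2007] construct a $G$-tree with infinite edge stabilizers and a $G$-retract of its vertex set which is not the vertex set of any $G$-tree.

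## References

DICKS, W. [2018], An improved proof of the Almost Stability Theorem, arXiv:1811.00913.

DICKS, W., DUNWOODY, M. J. [1989], *Groups Acting on Graphs*, Cambridge University Press.

DICKS, W., DUNWOODY, M. J. [2007], Retracts of vertex sets of trees and the almost stability theorem, *J. Group Theory* 10; arXiv:math/0510151.

DUNWOODY, M. J. [2016], Structure trees, networks and almost invariant sets, arXiv:1601.06965.

DUNWOODY, M. J. [2022], The Kropholler Conjecture, arXiv:2205.04375.

DUNWOODY, M. J., ROLLER, M. A. [1993], Splitting groups over polycyclic-by-finite subgroups, *Bull. London Math. Soc.* 25.

GRANT, M., MEIR, E., PATCHKORIA, I. [2022], Equivariant dimensions of groups with operators, *Groups Geom. Dyn.* 16; numbering as in arXiv:1912.01692.

GUIRARDEL, V., LEVITT, G. [2007], Deformation spaces of trees, *Groups Geom. Dyn.* 1; arXiv:math/0605545.

HAGEN, M. F., TOUIKAN, N. W. M. [2019], Panel collapse and its applications, *Groups Geom. Dyn.* 13; arXiv:1712.06553.

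HENSEL, S., KIELAK, D. [2018], Nielsen realisation by gluing: limit groups and free products, *Michigan Math. J.* 67; arXiv:1601.02187.

KROPHOLLER, P. H. [1993], A group theoretic proof of the torus theorem, in *Geometric Group Theory*, Vol. 1, Cambridge University Press.

KROPHOLLER, P. H., ROLLER, M. A. [1989], Relative ends and duality groups, *J. Pure Appl. Algebra* 61.

PETROSYAN, N. [2026], Boundary rank, gate projections and the Kropholler conjecture, arXiv:2612.34594.

ROLLER, M. A. [1998], *Poc Sets, Median Algebras and Group Actions*, Habilitationsschrift, Regensburg; arXiv:1607.07747.

SAGEEV, M. [1995], Ends of group pairs and non-positively curved cube complexes, *Proc. London Math. Soc.* 71.
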